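# Empirical Bayes Message Passing Has Polylogarithmic Regret

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vector $\theta\in\mathbb R^n$ with i.i.d. entries is to be estimated from $m=\delta n$ noisy Gaussian measurements. The prior has bounded support and is otherwise unknown, as is the noise level. We analyze approximate message passing (AMP) with a nonparametric empirical Bayes denoiser, and compare it with the exact posterior mean under the true prior. Wherever AMP is asymptotically Bayes optimal, phase boundaries excepted, its total squared error exceeds that of the posterior mean by at most a constant times $(\log n)^{14}$. The algorithm runs in polynomial time, and no estimator can make the worst-case excess tend to zero. The optimal regret in this region is thus determined up to logarithmic factors. To our knowledge, the best previous guarantee for AMP was $o(n)$, even with the prior known.

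*Keywords:* Empirical Bayes, Compressed sensing, Approximate message passing, Regret, Nonparametric maximum likelihood, Cavity method

## 1 Introduction

Suppose that we wish to recover $\theta\in\mathbb R^n$ from
$$y=A\theta+w. \tag{1.1}$$
The observed matrix $A\in\mathbb R^{m\times n}$ has i.i.d. $\mathcal N(0,1/m)$ entries, $w\sim\mathcal N(0,\sigma^2I)$, and the entries of $\theta$ are i.i.d. with law $G$. These three objects are independent, and $\delta:=m/n$. The statistician knows only that $G$ belongs to $\mathcal P_B$, the set of distributions on $[-B,B]$. Sparse vectors correspond to priors with an atom at zero.

An oracle that knew $G$ and $\sigma$, and had unlimited computing power, would use $\bar\theta:=\mathbb E[\theta\mid A,y]$. The *regret* of an estimator is its excess risk over this oracle:
$$\mathrm{Reg}(\hat\theta):=\mathbb E\|\hat\theta-\theta\|^2-\mathbb E\|\bar\theta-\theta\|^2=\mathbb E\|\hat\theta-\bar\theta\|^2 .$$
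The regret is not normalized: each of the two risks is of order $n$.

AMP [1, 2] reduces (1.1) to a sequence of denoising problems in approximately Gaussian noise. Srinath and Venkataramanan [3] solved each of these problems with an empirical Bayes rule fitted to the current iterate. For the denoising problem alone, they proved that a hybrid of their rule and soft-thresholding comes within $O(\sqrt n)$ of the better of the two risks. Their evidence for AMP was numerical. The underlying question is how much such an algorithm loses against the best possible estimator. Fan, Shen, Wang and Wu [4] pose it in general form: when $m$ is proportional to $n$, how does the optimal regret scale, and can it be attained efficiently?

Concentration inequalities for the loss cannot take us below order $\sqrt n$, since the loss itself fluctuates on that scale. We instead compare the two *vectors* $\hat\theta$ and $\bar\theta$, by showing that both nearly solve the same stable system of equations.

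The paper establishes the following.

- Sec. 2 defines AMP with a nonparametric maximum likelihood denoiser. Sec. 3 describes the *regular* parameters $(G,\delta,\sigma)$, for which our bounds hold. For every $G$ and $\sigma$ and almost every $\delta$, either the parameters are regular or AMP is known to lose order $n$ even with the true prior.
- Theorem 1 shows that for regular parameters the regret is $O(\log^{14}n)$ after $O(\log n)$ iterations. This single bound covers the cost of learning the prior and the cost of replacing the posterior mean by an efficient algorithm.
- Theorem 2 shows that a typical posterior marginal is within $n^{-1/2}$, up to logarithms, of a scalar posterior evaluated at the AMP iterate.
- Theorem 3 shows that the worst-case regret of every estimator is bounded away from zero.

We have not optimized the exponent 14, and we do not determine the exact power of $\log n$. Unbounded priors, non-Gaussian designs and the phase boundaries are not covered.

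### 1.1 Related Work

For direct observations ($A=I$), Jiang and Zhang [5] obtained regret $O(\log^5n)$ using the nonparametric maximum likelihood estimator (NPMLE). For compactly supported priors the optimal order is $(\log n/\log\log n)^2$. The lower bound is due to Polyanskiy and Wu [6], and the upper bound to Chen and Wu [7]. In that model the oracle is an explicit entrywise function, whereas in (1.1) it is an $n$-dimensional integral. Estimation of the prior in regression is studied in [4, 8, 9].

Parametric priors are learned within AMP in [10, 11], and the NPMLE is used within AMP for principal component analysis in [12]. The guarantees in [11, 12] concern limits of normalized errors. For a known prior, the replica formula proved in [13, 14] shows that AMP has regret $o(n)$ in the region considered here. Celentano, Fan, Lin and Mei [15] showed that a local minimizer of the Thouless–Anderson–Palmer (TAP) free energy is within squared distance $o(n)$ of $\bar\theta$, and that this free energy is locally convex. Finite-sample analyses of AMP [16, 17] compare the iterates with state evolution, rather than with $\bar\theta$.

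Our proof uses several existing ideas:

- The decomposition of an AMP iterate into a Gaussian vector and a residual is due to Li and Wei [17], building on [2, 18].
- Gaussian comparison after conditioning on AMP was introduced by Celentano [19]. Lemma 4.2 is a variant of the local convexity in [15].
- Lemma 4.3 is a cavity computation in the tradition of [20].
- The control of the posterior covariance by the value of one more measurement is used in [13].
- Lemma 4.4 uses the blowing-up method of information theory.

The main new steps are a contraction for the AMP residual that tolerates a learned denoiser, a list-decoding argument for Lemma 4.4, and the recursion (4.5).

*Notation:* $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm. Scalar functions act entrywise on vectors. The variables $\Theta\sim G$ and $Z\sim\mathcal N(0,1)$ are independent. We put $\ell:=\log n$ and $T:=\lceil\ell^2\rceil$. The constant $K$, and the constants in $O(\cdot)$, depend only on $B$ and on the set $\mathcal K$ of Assumption A. They may change from line to line. For vectors, $O(\cdot)$ refers to the norm. In the proofs $n$ is taken sufficiently large.

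## 2 Empirical Bayes AMP

For $F\in\mathcal P_B$ and $\tau>0$, with $\phi_\tau$ the $\mathcal N(0,\tau^2)$ density, let
$$p_{F,\tau}(x):=\int\phi_\tau(x-u)F(du),\qquad \eta_{F,\tau}(x):=\frac{\int u\,\phi_\tau(x-u)F(du)}{p_{F,\tau}(x)}=x+\tau^2(\log p_{F,\tau})'(x).$$
The derivatives of $\eta_{F,\tau}$ are rescaled posterior cumulants. Hence $|\eta_{F,\tau}|\le B$ and $0\le\eta'_{F,\tau}\le B^2/\tau^2$. For $\tau$ in a compact subset of $(0,\infty)$, the second and third derivatives are uniformly bounded, and $|\partial_\tau\eta_{F,\tau}(x)|\le K(1+|x|)$.

Starting from $\theta^0=0$ and $z^0=y$, the algorithm computes
$$\begin{aligned}
r^t&=\theta^t+A^Tz^t,&\hat\tau_t^2&=\|z^t\|^2/m,&\eta_t&=\eta_{\hat G_t,\hat\tau_t},\\
\theta^{t+1}&=\eta_t(r^t),&b_t&=\frac1m\sum_{j=1}^n\eta_t'(r^t_j),&z^{t+1}&=y-A\theta^{t+1}+b_tz^t .
\end{aligned}\tag{2.1}$$
Here $\hat G_t$ maximizes $F\mapsto\sum_j\log p_{F,\hat\tau_t}(r_j^t)$, to within 1, over distributions on the grid $\{iB/n:|i|\le n\}$. An iteration consists of two matrix–vector products and a concave maximization in $2n+1$ variables. Neither $G$ nor $\sigma$ is used.

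Rounding $G$ to the grid changes $\log p_{G,\tau}(x)$ by at most $B(|x|+B)/(n\tau^2)$. So whenever $\hat\tau_t\ge\sigma/2$ and $\|r^t\|=O(\sqrt n)$,
$$\sum_{j=1}^n\log\frac{p_{\hat G_t,\hat\tau_t}(r^t_j)}{p_{G,\hat\tau_t}(r^t_j)}\ge-K. \tag{2.2}$$
This is the only property of $\hat G_t\in\mathcal P_B$ that we use. The results therefore also hold for $\hat G_t=G$, and for maximum likelihood over any subfamily of $\mathcal P_B$ containing $G$.

## 3 State Evolution and Regular Parameters

For $s>0$, define the state evolution map and the replica potential by
$$\Phi(s):=\sigma^2+\frac1\delta\,\mathbb E\big(\Theta-\eta_{G,\sqrt s}(\Theta+\sqrt sZ)\big)^2,$$
$$\mathcal I(s):=I(\Theta;\Theta+\sqrt sZ)+\frac\delta2\Big(\log\frac s{\sigma^2}+\frac{\sigma^2}s-1\Big).$$
The derivative formulas for the scalar Gaussian channel [21] give
$$\Phi'(s)=\frac1\delta\,\mathbb E\,\eta'_{G,\sqrt s}(\Theta+\sqrt sZ)^2,\qquad \mathcal I'(s)=\frac{\delta\,(s-\Phi(s))}{2s^2}.$$
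Let $\tau_0^2=\sigma^2+\mathbb E\Theta^2/\delta$ and $\tau_{t+1}^2=\Phi(\tau_t^2)$. Since $\Phi$ is nondecreasing and at most $\tau_0^2$, this sequence decreases to the largest fixed point $\tau_*^2$ of $\Phi$.

We call $(G,\delta,\sigma)$ **regular** if $\tau_*^2$ is the unique minimizer of $\mathcal I$ and $\Phi'(\tau_*^2)<1$. For example, it suffices that $\Phi$ has a single fixed point, with slope less than one there.

**Note 1.** Fix $\sigma$ and a nondegenerate $G$. The function $\delta\mapsto\min\mathcal I$ is concave, and distinct minimizers give distinct supergradients. So the minimizer is unique for all but countably many $\delta$. A fixed point of slope one occurs only when $\delta$ is a critical value of the smooth function $s\mapsto\mathbb E(\Theta-\eta_{G,\sqrt s}(\Theta+\sqrt sZ))^2/(s-\sigma^2)$. These values form a null set by Sard's theorem.

Thus, for almost every $\delta$, regularity fails only when the minimizer is smaller than $\tau_*^2$. This is the *hard phase*. There AMP has regret of order $n$ even when $G$ is known, and no efficient Bayes optimal method is believed to exist [14].

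Give $\mathcal P_B$ the weak topology. Then $\Phi$, $\Phi'$ and $\mathcal I$ are jointly continuous in $(s,G,\delta,\sigma)$. Hence the regular triples form an open set, on which $\tau_*$ is continuous. The ratio $(\Phi(s)-\tau_*^2)/(s-\tau_*^2)$ extends continuously to $s\in[\tau_*^2,\tau_0^2]$ and is less than one there. So on any compact set of regular triples there is a $\lambda<1$ with
$$0\le\tau_t^2-\tau_*^2\le K\lambda^t. \tag{3.1}$$

We write
$$\eta_*:=\eta_{G,\tau_*},\qquad\rho:=\sqrt{\Phi'(\tau_*^2)},\qquad\mu:=\tau_*^2-\sigma^2,\qquad\kappa:=\tau_*^2/\sigma^2,\qquad Q_*:=\mu/\kappa .$$
Let $\nu_x$ be the law of $\Theta$ given $\Theta+\tau_*Z=x$. It has mean $\eta_*(x)$ and variance $\tau_*^2\eta_*'(x)$. Therefore
$$\delta^{-1}\mathbb E\,\eta_*'(\Theta+\tau_*Z)=1-1/\kappa,\qquad\delta^{-1}\mathbb E\,\eta_*'(\Theta+\tau_*Z)^2=\rho^2. \tag{3.2}$$

## 4 Main Results

### 4.1 Regret of Empirical Bayes AMP

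**Assumption A:** The triple $(G,m/n,\sigma)$ lies in a fixed compact set $\mathcal K$ of regular triples.

**Theorem 1.** *Under Assumption A, there are constants $K_0$ and $K$ such that the iterates (2.1) satisfy*
$$\mathrm{Reg}(\theta^t)=\mathbb E\big\|\theta^t-\mathbb E[\theta\mid A,y]\big\|^2\le K(\log n)^{14}$$
*for all $n\ge2$ and $K_0\log n\le t\le\lceil\log^2n\rceil$.*

For large $n$, the choice $t=\lceil\log^2n\rceil$ is valid and requires no knowledge of $\mathcal K$.

*Proof.* Put $\hat\theta=\theta^t$. For $x\in\mathbb R^n$, define
$$\mathsf r(x):=x+\kappa A^T(y-Ax),\qquad\Psi(x):=\eta_*(\mathsf r(x)).$$
The equation $x=\Psi(x)$ is the TAP equation of the model. We use four lemmas, which are proved in Sec. 5. The first two say that $\hat\theta$ nearly solves this equation, and that the equation is stable near $\hat\theta$.

**Lemma 4.1.** *With probability at least $1-n^{-20}$,*
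$$\|\hat\theta-\Psi(\hat\theta)\|+\|\mathsf r(\hat\theta)-r^t\|\le K\ell^7,$$
$$\big|\|\theta-\hat\theta\|^2-m\mu\big|+\big|\|A(\theta-\hat\theta)\|^2-mQ_*\big|\le K\ell^7\sqrt n .$$

**Lemma 4.2.** *There is a constant $\epsilon_0>0$ such that, with probability at least $1-n^{-20}$, every $x$ with $\|x-\hat\theta\|^2\le\epsilon_0n$ satisfies*
$$\|x-\hat\theta\|^2\le K\Big(\|x-\Psi(x)\|^2+\frac1n\langle\theta-\hat\theta,x-\hat\theta\rangle^2+\ell^{14}\Big).$$

The other two lemmas concern oracles with slightly more information. Let $(A_k,y_k)$ consist of $(A,y)$ and $k$ further measurements, again with $\mathcal N(0,1/m)$ coefficients and noise variance $\sigma^2$. For $0\le k,i\le T+1$, let $\mathcal F_{k,i}$ be generated by $A_k$, $y_k$ and $\theta_1,\dots,\theta_i$. Let $\bar\theta_{k,i}$ and $\Sigma_{k,i}$ be the conditional mean and covariance of $\theta$ given $\mathcal F_{k,i}$.

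*Replicas* $\theta^{(1)},\theta^{(2)}$ for $\mathcal F_{k,i}$ are conditionally independent draws from this conditional law. Each replica has the same joint law with the data as $\theta$ does.

**Lemma 4.3.** *Let $k\le T$ and $\bar r=\bar\theta_{k,k}+\kappa A_k^T(y_k-A_k\bar\theta_{k,k})$. For replicas for $\mathcal F_{k,k+1}$, put*
$$Q_{ab}:=\frac1m\big\langle A_k(\theta^{(a)}-\bar\theta_{k,k+1}),\,A_k(\theta^{(b)}-\bar\theta_{k,k+1})\big\rangle,\qquad W_k:=\mathbb E\big[(Q_{11}-Q_*)^2+Q_{12}^2\big].$$
*Then for every $j>k$,*
$$\mathbb E\,\mathrm{TV}\big(\mathrm{Law}(\theta_j\mid\mathcal F_{k,k}),\,\nu_{\bar r_j}\big)^2\le K(W_k+1/n).$$

**Lemma 4.4.** *Fix $\epsilon>0$. For all large $n$, uniformly over $\mathcal K$ and $k,i\le T+1$, replicas for $\mathcal F_{k,i}$ satisfy*
$$\mathbb P\big(\|\theta^{(1)}-\theta^{(2)}\|^2\le(2\mu-\epsilon)m\big)\le n^{-20}.$$

Let $\Delta_{k,i}=\bar\theta_{k,i}-\hat\theta$ and $D_k=\mathbb E\|\Delta_{k,k}\|^2$, so that the regret is $D_0$. Since $\hat\theta$ is $\mathcal F_{0,0}$-measurable,
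$$\mathbb E\|\Delta_{k,i}\|^2=\mathbb E\|\hat\theta-\theta\|^2-\mathbb E\operatorname{tr}\Sigma_{k,i},$$
which is nondecreasing in $k$ and in $i$. Below, $k\le T$ and $i\in\{k,k+1\}$. We use the bound $\|A_k\|\le K$ freely. Its failure contributes an exponentially small amount to each expectation.

*Step 1: A coarse bound.* Fix $\epsilon>0$. For replicas for $\mathcal F_{k,i}$,
$$2\langle\theta^{(1)}-\hat\theta,\theta^{(2)}-\hat\theta\rangle=\|\theta^{(1)}-\hat\theta\|^2+\|\theta^{(2)}-\hat\theta\|^2-\|\theta^{(1)}-\theta^{(2)}\|^2 .$$
By Lemmas 4.1 and 4.4, this is at most $\epsilon n$ except with probability $3n^{-20}$. The inner product is always at most $4B^2n$, and its conditional mean is $\|\Delta_{k,i}\|^2$. Markov's inequality then gives, for large $n$,
$$\mathbb P(\|\Delta_{k,i}\|^2>\epsilon n)\le n^{-10},\qquad\mathbb E\|\Delta_{k,i}\|^4\le\epsilon nD_{k+1}+1. \tag{4.1}$$

*Step 2: The value of one measurement.* Let $(a,\tilde y)$ be the $(k+1)$th additional measurement, and write $\Sigma=\Sigma_{k,i}$. Consider the estimator $\bar\theta_{k,i}+c\,\Sigma a\,(\tilde y-\langle a,\bar\theta_{k,i}\rangle)$. Given $\mathcal F_{k,i}$, its risk is smaller than that of $\bar\theta_{k,i}$ by
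$$2c\,\mathbb E_a\|\Sigma a\|^2-c^2\,\mathbb E_a\big[\|\Sigma a\|^2(\sigma^2+a^T\Sigma a)\big]\ge\frac{\|\Sigma\|_F^2}m\Big(2c-c^2\Big(\sigma^2+\frac{3\operatorname{tr}\Sigma}m\Big)\Big).$$
This estimator is $\mathcal F_{k+1,k+1}$-measurable, and $\operatorname{tr}\Sigma\le B^2n$. Taking $c$ to be a small constant gives
$$\mathbb E\|\Sigma_{k,i}\|_F^2\le Kn(D_{k+1}-D_k). \tag{4.2}$$

*Step 3: The posterior mean nearly solves the TAP equation.* Write $\Delta=\Delta_{k,k+1}$, $\Sigma=\Sigma_{k,k+1}$ and $e=\theta-\bar\theta_{k,k+1}$. The conditional mean of $Q_{12}^2$ is $\|A_k\Sigma A_k^T\|_F^2/m^2\le K\|\Sigma\|_F^2/n^2$.

Next, $mQ_{11}$ has the law of $\|A_ke\|^2$. Let $A_+$ and $w_+$ be the $k$ additional rows and their noise. Then $A_+e=\mathbb E[w_+\mid\mathcal F_{k,k+1}]-w_+$, so $\mathbb E\|A_+e\|^4\le Kk^2$. For the original rows,
$$\|Ae\|^2=\|A(\theta-\hat\theta)\|^2-2\langle Ae,A\Delta\rangle-\|A\Delta\|^2 .$$
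The inner product has conditional second moment at most $K\|\Sigma\|\|\Delta\|^2\le K(\|\Sigma\|_F^2+\|\Delta\|^4)$. Lemma 4.1, (4.1) and (4.2) therefore give
$$nW_k\le K\big(\ell^{14}+D_{k+1}-D_k+\epsilon D_{k+1}\big). \tag{4.3}$$

The means of two laws on $[-B,B]$ differ by at most $2B$ times their total variation distance. Also $\bar r-\mathsf r(\bar\theta_{k,k})=\kappa A_+^T\mathbb E[w_+\mid\mathcal F_{k,k}]$ has mean square norm at most $Kk$. Apply Lemma 4.3 to the coordinates $j>k$, and bound each of the other $k$ coordinates by $2B$. This yields
$$\mathbb E\|\bar\theta_{k,k}-\Psi(\bar\theta_{k,k})\|^2\le K(nW_k+\ell^2). \tag{4.4}$$

*Step 4: The recursion.* Take $\epsilon\le\epsilon_0$ and apply Lemma 4.2 at $x=\bar\theta_{k,k}$. By (4.1), this is allowed outside an event of probability $2n^{-10}$. Moreover,
$$\mathbb E\langle\theta-\hat\theta,\Delta_{k,k}\rangle^2=\mathbb E\big[\|\Delta_{k,k}\|^4+\Delta_{k,k}^T\Sigma_{k,k}\Delta_{k,k}\big]\le\mathbb E\big[2\|\Delta_{k,k}\|^4+\|\Sigma_{k,k}\|_F^2\big].$$
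Combining this with (4.1)–(4.4), we obtain
$$D_k\le K\big(\ell^{14}+D_{k+1}-D_k+\epsilon D_{k+1}\big),\qquad0\le k\le T, \tag{4.5}$$
where $K$ does not depend on $\epsilon$. Choose $\epsilon\le1/(2K)$. Then
$$D_k\le\vartheta D_{k+1}+\ell^{14},\qquad\vartheta:=\frac{K+1/2}{K+1}<1 .$$
Since $D_{T+1}\le4B^2n$ and $n\vartheta^T\to0$, iterating gives $D_0\le D_1\le K\ell^{14}$. Bounded values of $n$ are absorbed into $K$. ∎

### 4.2 Posterior Marginals and Correlations

**Theorem 2.** *Under the conditions of Theorem 1,*
$$\sum_{j=1}^n\mathbb E\,\mathrm{TV}\big(\mathrm{Law}(\theta_j\mid A,y),\,\nu_{r_j^t}\big)^2\le K(\log n)^{14},\qquad\mathbb E\|\mathrm{Cov}(\theta\mid A,y)\|_F^2\le Kn(\log n)^{14}.$$

*Proof.* The second bound is (4.2) with $k=i=0$, since $D_1\le K\ell^{14}$. Lemma 4.3 and (4.3) give the first bound with $\mathsf r(\bar\theta)$ in place of $r^t$. To replace it, use $\mathrm{TV}(\nu_x,\nu_{x'})\le K|x-x'|$. By Lemma 4.1, $\|\mathsf r(\bar\theta)-r^t\|\le K(\|\bar\theta-\hat\theta\|+\ell^7)$ outside an event of probability $2n^{-20}$, and Theorem 1 completes the proof. ∎

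For a known sparse prior, AMP thus computes the posterior inclusion probabilities $\mathbb P(\theta_j\ne0\mid A,y)$ with root mean square error $O(\log^7n/\sqrt n)$.

### 4.3 A Lower Bound

**Theorem 3.** *Fix $\sigma>0$ and $G\in\mathcal P_B$ that is not a point mass, and let $m/n\to\delta\in(0,\infty)$. Let $G_n(du)\propto e^{u/\sqrt n}G(du)$. Then, with subscripts indicating the true prior,*
$$\liminf_{n\to\infty}\ \inf_{\hat\theta}\ \max\{\mathrm{Reg}_G(\hat\theta),\mathrm{Reg}_{G_n}(\hat\theta)\}>0 .$$

*Proof.* See Sec. 5.6. ∎

Hence, over any sufficiently small neighborhood of a regular triple, the minimax regret lies between a positive constant and $K\log^{14}n$. The upper bound is attained in polynomial time.

## 5 Proofs

### 5.1 Mathematical Preliminaries

We rely on three results from the literature.

**Fact 1** (from [7, Theorem 1], after rescaling). *Let $F,G\in\mathcal P_B$ and $\tau\ge\sigma/2$, and put $\mathfrak h^2=\int(\sqrt{p_{F,\tau}}-\sqrt{p_{G,\tau}})^2$. Then*
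$$\mathbb E\big[(\eta_{F,\tau}-\eta_{G,\tau})(\Theta+\tau Z)\big]^2\le K\tau^2\,\mathfrak h^2\log(e^2/\mathfrak h).$$

**Fact 2** (Replica formula [14, Theorem 1]; see also [13]). *For fixed $G\in\mathcal P_B$ and $\sigma>0$, if $m/n\to\delta\in(0,\infty)$ then $n^{-1}I(\theta;y\mid A)\to\min_{s>0}\mathcal I(s)$.*

The same limit holds when $G$ and $\sigma$ vary with $n$ and converge. Indeed,
$$I(\theta;y\mid A)=-\frac m2-\mathbb E\log\int e^{-\|w+A(\theta-x)\|^2/2\sigma^2}G^{\otimes n}(dx).$$
Coupling the coordinates shows that the right side is $O(n)$-Lipschitz in $\sigma$, and in $G$ for the quadratic Wasserstein distance.

**Fact 3** (Gordon's inequality [22, 23]). *Let $a(s)\in\mathbb R^n$, $b(s')\in\mathbb R^m$ and $\psi(s,s')\in\mathbb R$ be continuous in indices $s,s'$ that range over compact sets. Let $\tilde A\in\mathbb R^{m\times n}$, $g\in\mathbb R^m$ and $h\in\mathbb R^n$ have i.i.d. $\mathcal N(0,1/m)$ entries. Then for every $c$,*
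$$\mathbb P\Big(\min_s\max_{s'}\big\{\langle b,\tilde Aa\rangle+\psi\big\}<c\Big)\le2\,\mathbb P\Big(\min_s\max_{s'}\big\{\|a\|\langle g,b\rangle+\|b\|\langle h,a\rangle+\psi\big\}\le c\Big).$$

We next describe the part of $A$ that the algorithm sees. Put $q^s=\theta-\theta^s$. Let $u_0,\dots,u_T$ and $v_0,\dots,v_T$ be the Gram–Schmidt orthonormalizations of $q^0,\dots,q^T$ and $z^0,\dots,z^T$. If a vector lies in the span of its predecessors, a new orthogonal unit vector is chosen by a fixed rule. Let $U,V$ be the matrices with these columns, and $P_U,P_V$ the projections onto their ranges.

**Lemma 5.1.** *There are vectors $g_s\in\mathbb R^m$ and $h_s\in\mathbb R^n$, $0\le s\le T$, with i.i.d. $\mathcal N(0,1/m)$ entries independent of $(\theta,w)$, such that*
$$A=L+H^T+E+P_V^\perp AP_U^\perp,\qquad L:=\sum_{s\le T}g_su_s^T,\qquad H:=\sum_{s\le T}h_sv_s^T. \tag{5.1}$$
*Here $E=-V\Gamma U^T$, and each entry of $\Gamma$ is $\mathcal N(0,1/m)$. The variables $\theta,w,(g_s),(h_s)$ determine the iterates. Given them, the last term in (5.1) has the law of $P_V^\perp\tilde AP_U^\perp$, where $\tilde A$ is an independent copy of $A$.*

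*Proof.* Condition on $(\theta,w)$, and reveal $Au_0,A^Tv_0,Au_1,A^Tv_1,\dots$ in this order. Each direction is determined by what was revealed before it. The block of $A$ orthogonal to all earlier directions therefore remains conditionally Gaussian with its original law.

Let $g_s$ be the projection of $Au_s$ orthogonal to $v_0,\dots,v_{s-1}$, completed by independent $\mathcal N(0,1/m)$ coordinates along those vectors. Define $h_s$ in the same way from $A^Tv_s$ and $u_0,\dots,u_s$. Each new vector is $\mathcal N(0,I/m)$ given the past.

By construction, $P_V^\perp(A-L-H^T)P_U=0$ and $P_V(A-L-H^T)P_U^\perp=0$. Also $\langle v_s,Au_i\rangle$ equals $\langle h_s,u_i\rangle$ for $s<i$, and $\langle v_s,g_i\rangle$ for $s\ge i$. So (5.1) holds with $\Gamma_{si}=\langle v_s,g_i\rangle$ for $s<i$ and $\Gamma_{si}=\langle h_s,u_i\rangle$ for $s\ge i$. In each case the unit vector is determined before the Gaussian vector. ∎

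Add one more independent pair $g_{T+1},h_{T+1}$. Let $N_j\in\mathbb R^{T+2}$ collect the $j$th coordinates of $\sqrt m\,h_0,\dots,\sqrt m\,h_{T+1}$. The $N_j$ are i.i.d. standard Gaussian vectors, independent of $\theta$. Define
$$x_j(c):=\theta_j+\langle c,N_j\rangle,\qquad J:=[\sigma/2,2\tau_0],\qquad\Lambda:=\ell^5,$$
and let $\mathcal D:=\{\eta_{F,\tau}:F\in\mathcal P_B,\ \tau\in J\}$. In the next lemma, expectations are taken with $c,\tilde c,\eta,\tilde\eta$ held fixed.

**Lemma 5.2.** *With probability at least $1-n^{-30}$, the following hold simultaneously for all $c,\tilde c$ with norms in $J$, all $\eta,\tilde\eta\in\mathcal D$ and all $F\in\mathcal P_B$.*

*(a) Let $\varphi(u,x)$ be one of $u-\eta$, $(u-\eta)^2$, $\eta'$, $(\eta')^2$, $(u-\eta)\eta'$, $(u-\eta)\eta''$, with $\eta$ and its derivatives evaluated at $x$. For $k=0,1,2$, the sum $\sum_j\varphi(\theta_j,x_j(c))N_j^{\otimes k}$ is within Frobenius distance $\Lambda\sqrt n$ of its expectation.*

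*(b) $\|\eta(x(c))-\tilde\eta(x(\tilde c))\|\le\big(\mathbb E\|\eta(x(c))-\tilde\eta(x(\tilde c))\|^2\big)^{1/2}+\Lambda$.*

*(c) With $\tau=\|c\|$ and $\mathfrak h$ as in Fact 1, $\sum_j\log(p_{F,\tau}/p_{G,\tau})(x_j(c))\le-n\mathfrak h^2+\Lambda$.*

*(d) We have $\max_j\|N_j\|\le K\ell$, $\ \sum_j\langle c,N_j\rangle^4\le4n\|c\|^4$ and $\|A\|+\|H\|\le K$. The Gram matrix of $(w/(\sigma\sqrt m),g_0,\dots,g_{T+1})$ is within $\Lambda/\sqrt n$ of the identity. Finally, $\|E\|+\|P_Vg_{T+1}\|+\|P_Uh_{T+1}\|\le\Lambda/\sqrt n$.*

*Proof.* See Appendix A. ∎

### 5.2 Proof of Lemma 4.1

We work on the event of Lemma 5.2. Define
$$x^s:=\theta+Hz^s,\qquad\xi^s:=r^s-x^s,\qquad\zeta^s:=z^s-w-Lq^s .$$
Then $x^s=x(c^s)$ with $c^s=(V^Tz^s/\sqrt m,\,0)$, and $\|c^s\|=\hat\tau_s$. Write $\mathbb E_s\varphi$ for $\mathbb E\varphi(\Theta,\Theta+\hat\tau_sZ)$, computed with $\hat\tau_s$ and the denoisers held fixed. When $\hat\tau_s\in J$, part (a) and Stein's lemma give
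$$H^T\varphi(\theta,x^s)=\delta^{-1}\mathbb E_s[\partial_x\varphi]\,z^s+O(\Lambda) \tag{5.2}$$
for the functions $\varphi$ listed there.

By (2.1), $z^{s+1}=w+Aq^{s+1}+b_sz^s$ and $r^s=\theta-q^s+A^Tz^s$. Inserting (5.1) and using part (d), we get
$$\zeta^{s+1}=H^Tq^{s+1}+b_sz^s+O(\Lambda), \tag{5.3}$$
$$\xi^s=L^Tz^s-q^s+O(\Lambda)=L^T\zeta^s+O(\Lambda). \tag{5.4}$$

We prove by induction that for all $s\le T$,
$$\|\zeta^s\|\le\ell\Lambda,\qquad|\hat\tau_s^2-\tau_s^2|\le\ell^2\Lambda/\sqrt n. \tag{5.5}$$
For $s=0$ we have $\zeta^0=H^T\theta+E\theta$. Part (a) with $\eta=0$, together with part (d), gives $\zeta^0=O(\Lambda)$ and $\hat\tau_0^2=\tau_0^2+O(\Lambda/\sqrt n)$.

Now suppose that (5.5) holds for all $s\le S$. For these $s$ we have $\hat\tau_s\in J$, $\|\xi^s\|\le K\ell\Lambda$ and $\|r^s\|\le K\sqrt n$. The constants below do not depend on $S$.

*Step 1: The learned denoiser.* Let $s\le S$, and put
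$$X^2=n\,\mathbb E_s(\eta_s-\eta_{G,\hat\tau_s})^2,\qquad\psi=\log(p_{\hat G_s,\hat\tau_s}/p_{G,\hat\tau_s}).$$
Then $\psi'=(\eta_s-\eta_{G,\hat\tau_s})/\hat\tau_s^2$ and $|\psi''|\le K$. By (2.2), Taylor's theorem and parts (b) and (c),
$$-K\le\sum_j\psi(x_j^s+\xi^s_j)\le-n\mathfrak h^2+\Lambda+K(X+\Lambda)\ell\Lambda+K\ell^2\Lambda^2 .$$
Fact 1 gives $X^2\le K\ell(n\mathfrak h^2+1)$. Hence $X^2\le K\ell(\ell\Lambda X+\ell^2\Lambda^2)$, which implies
$$\big(n\,\mathbb E_s(\eta_s-\eta_{G,\hat\tau_s})^2\big)^{1/2}\le K\ell^2\Lambda. \tag{5.6}$$
The second derivatives are uniformly bounded, so (5.6) forces $\eta_s'-\eta'_{G,\hat\tau_s}\to0$ uniformly on compact sets. With (3.1), this gives
$$\delta^{-1}\mathbb E_s(\eta_s')^2=\rho^2+O(\lambda^s)+o(1), \tag{5.7}$$
uniformly in $s\le S$.

*Step 2: The increments.* Suppose that $(Z_1,Z_2)$ is a centered Gaussian pair, independent of $\Theta$, with both variances $\tau_*^2$ and correlation $\varrho$. The Hermite expansion and the inequality $1-\varrho^k\le k(1-\varrho)$ give
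$$\mathbb E\big(\eta_*(\Theta+Z_1)-\eta_*(\Theta+Z_2)\big)^2\le\delta\rho^2\,\mathbb E(Z_1-Z_2)^2 .$$

For $1\le s\le S$ we have $q^s-q^{s+1}=\eta_s(x^s)-\eta_{s-1}(x^{s-1})+O(\ell\Lambda)$. Apply part (b). In the resulting expectation, replace both denoisers by $\eta_*$ and rescale both noises to variance $\tau_*^2$. By (3.1), (5.5) and (5.6), these replacements cost $K(\sqrt n\lambda^s+\ell^2\Lambda)$. Since $\|c^s-c^{s-1}\|=\|z^s-z^{s-1}\|/\sqrt m$, we obtain
$$\|q^{s+1}-q^s\|\le\rho\|z^s-z^{s-1}\|+K(\sqrt n\lambda^s+\ell^2\Lambda).$$
The definition of $\zeta^s$ and part (d) give $\|z^s-z^{s-1}\|\le\|q^s-q^{s-1}\|+K\ell\Lambda$. So there is a constant $\lambda_1<1$ such that
$$\|q^{s+1}-q^s\|+\|z^s-z^{s-1}\|\le K(\sqrt n\lambda_1^s+\ell^2\Lambda),\qquad1\le s\le S. \tag{5.8}$$

*Step 3: The residual.* Assume now that $S<T$. In (5.3), expand $q^{s+1}=\theta-\eta_s(x^s+\xi^s)$ and $b_s$ in powers of $\xi^s$. The terms of order zero cancel up to $O(\Lambda)$, by (5.2) and part (a). The second-order remainders have $\ell_1$ norm at most $K\|\xi^s\|^2$. They contribute $o(1)$, because the rows of $H$ have norm at most $K\ell/\sqrt n$ and $\|z^s\|/m\le K/\sqrt n$. Using (5.4), we are left with
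$$\zeta^{s+1}=M_s\zeta^s+O(\Lambda),\qquad M_s:=\Big(\frac1mz^s\eta_s''(x^s)^T-H^T\mathrm{diag}(\eta_s'(x^s))\Big)L^T, \tag{5.9}$$
where $\|M_s\|\le K$. We show that $M_s$ is eventually a contraction in a suitable norm.

Let $e_s=z^s/\|z^s\|$ and $\Pi_s=I-e_se_s^T$. If $z\perp z^s$, then $(V^Tz,0)$ is orthogonal to $c^s$. So part (a) with $k=2$ gives
$$\|\mathrm{diag}(\eta_s'(x^s))\,H\Pi_s\|^2\le\delta^{-1}\mathbb E_s(\eta_s')^2+o(1).$$

In the direction $z^s$, (5.4) gives $L^Tz^s=\theta-\eta_s(x^s)+O(\|q^{s+1}-q^s\|+\ell\Lambda)$. Apply (5.2) to $\varphi=(u-\eta_s)\eta_s'$, for which $\partial_x\varphi=(u-\eta_s)\eta_s''-(\eta_s')^2$. The terms containing $\eta_s''$ cancel in $M_sz^s$, and we get
$$M_sz^s=\delta^{-1}\mathbb E_s(\eta_s')^2\,z^s+O(\|q^{s+1}-q^s\|+\ell\Lambda).$$

Fix $\epsilon\in(0,1)$. By (5.7) and (5.8), there is an $s_0$, not depending on $n$, such that for large $n$ and $s_0\le s\le S$,
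$$\|\Pi_sM_s\|\le\rho+\epsilon,\qquad\|M_se_s-\rho^2e_s\|\le\epsilon,\qquad\|e_s-e_{s-1}\|\le\epsilon .$$
Choose a constant $K_1\ge1$ with $\|M_s\|\le K_1(1-\rho)/4$, and define $|\zeta|_s:=|\langle e_s,\zeta\rangle|+K_1\|\Pi_s\zeta\|$. Splitting $\zeta$ into its components along and orthogonal to $e_s$ gives, for $s_0\le s<S$,
$$|M_s\zeta|_s\le\Big(\rho+\frac{1-\rho}4+K\epsilon\Big)|\zeta|_s,\qquad|\zeta|_{s+1}\le(1+K\epsilon)|\zeta|_s .$$
For a small enough $\epsilon$, (5.9) therefore yields $|\zeta^{s+1}|_{s+1}\le\frac{1+\rho}2|\zeta^s|_s+K\Lambda$ in this range. The first $s_0$ steps and the last step lose only a constant factor. Hence $\|\zeta^{S+1}\|\le K\Lambda\le\ell\Lambda$.

*Step 4: The noise level.* For $s\le S$, part (d) gives $\|z^{s+1}\|^2=m\sigma^2+\|q^{s+1}\|^2+O(\ell\Lambda\sqrt n)$. Part (a) gives $\|q^{s+1}\|^2=n\mathbb E_s(\Theta-\eta_s)^2+O(\ell\Lambda\sqrt n)$. Since $\eta_{G,\hat\tau_s}$ is the scalar posterior mean,
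$$\mathbb E_s(\Theta-\eta_s)^2=\mathbb E_s(\Theta-\eta_{G,\hat\tau_s})^2+\mathbb E_s(\eta_s-\eta_{G,\hat\tau_s})^2 .$$
By (5.6), we conclude that $\hat\tau_{s+1}^2=\Phi(\hat\tau_s^2)+O(\ell\Lambda/\sqrt n)$. The slope of $\Phi$ between $\hat\tau_s^2$ and $\tau_s^2$ is bounded, and is at most $(1+\rho^2)/2$ after a bounded number of steps. So the accumulated error is $O(\ell\Lambda/\sqrt n)$. This completes the induction.

*Step 5: Conclusion.* Let $K_0\ell\le t\le T$ with $K_0$ large, and note that $\ell^2\Lambda=\ell^7$. By (5.8), $z^t-z^{t-1}$ and $\theta^{t+1}-\theta^t$ are $O(\ell^7)$. Stein's lemma gives $\mathbb E_s\eta_s'=\mathbb E[Z\eta_s(\Theta+\hat\tau_sZ)]/\hat\tau_s$. With (5.5), (5.6), (3.2) and part (a), this shows that $b_{t-1}=1-1/\kappa+O(\ell^7/\sqrt n)$. Therefore
$$y-A\theta^t=z^t-b_{t-1}z^{t-1}=z^t/\kappa+O(\ell^7),$$
so that $\mathsf r(\theta^t)=r^t+O(\ell^7)$. Part (b) and (5.6) then give $\Psi(\theta^t)=\eta_t(r^t)+O(\ell^7)=\theta^t+O(\ell^7)$.

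The estimate for $\|q^t\|^2$ follows from Step 4. Finally,
$$Aq^t=z^t/\kappa-w+O(\ell^7)=(\kappa^{-1}-1)w+\kappa^{-1}Lq^t+O(\ell^7).$$
By part (d), its squared norm is $m[(1-\kappa^{-1})^2\sigma^2+\kappa^{-2}\mu]+O(\ell^7\sqrt n)$. The quantity in brackets equals $Q_*$. ∎

### 5.3 Proof of Lemma 4.2

Let $C_0=\mathrm{diag}(\eta_*'(x^t))$ and $q=q^t$. Call a diagonal matrix $C$ *admissible* if its entries lie in $[0,B^2/\tau_*^2]$ and $\|C-C_0\|_F\le\epsilon\sqrt n$. Put $\tilde C=C+\epsilon I$.

We claim that there are positive constants $\epsilon,c_1,K_2$ such that, with probability at least $1-2n^{-30}$,
$$\Delta^T\tilde C^{-1}\Delta-\|\Delta\|^2+\kappa\|A\Delta\|^2+\frac{K_2}m\langle q,\Delta\rangle^2\ge c_1\|\Delta\|^2 \tag{5.10}$$
for all $\Delta$ and all admissible $C$.

We may take $\|\Delta\|=1$. Bound $\kappa\|A\Delta\|^2$ from below by $\max_{\|z\|\le2}\{2\langle z,A\Delta\rangle-\|z\|^2/\kappa\}$. Condition as in Lemma 5.1 and apply Fact 3, minimizing over $(\Delta,C)$, with $g=g_{T+1}$ and $h=h_{T+1}$. In the comparison problem, $\langle z,A\Delta\rangle$ is replaced by
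$$\langle z,(L+H^T+E)\Delta\rangle+\|P_U^\perp\Delta\|\langle g,P_V^\perp z\rangle+\|P_V^\perp z\|\langle h,P_U^\perp\Delta\rangle .$$
It suffices to show that the value of this problem exceeds $c_1$ on the event of Lemma 5.2.

Given $\Delta$, choose $z$ and define $p$ and $\omega$ by
$$z=L\Delta+\|P_U^\perp\Delta\|g,\qquad p=Hz+\|P_V^\perp z\|h,\qquad\omega=|\langle q,\Delta\rangle|/\sqrt m .$$
Part (d) gives $\|z\|=1+o(1)$, and shows that the replaced term equals $1+\langle p,\Delta\rangle+o(1)$. Completing the square, the objective becomes
$$\|\tilde C^{-1/2}(\Delta+\tilde Cp)\|^2+\big(1-1/\kappa-p^T\tilde Cp\big)+K_2\omega^2+o(1). \tag{5.11}$$

We have $p_j=\langle c',N_j\rangle/\sqrt m$, where $c'=(V^Tz,\|P_V^\perp z\|)$ has norm $\|z\|$. The component of $c'$ along $c^t$ is $\langle z,z^t\rangle/\|z^t\|$. Since $z^t=w+Lq+\zeta^t$, part (d) gives $\langle z,z^t\rangle=\langle q,\Delta\rangle+o(\sqrt n)$. So this component is $O(\omega)+o(1)$. Part (a) and (3.2) now give
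$$p^TC_0p=1-1/\kappa+O(\omega^2)+o(1),\qquad\|C_0p\|^2=\rho^2+O(\omega^2)+o(1).$$
Replacing $C_0$ by $\tilde C$ changes these two quantities by at most $K\|\tilde C-C_0\|_F(\sum_jp_j^4)^{1/2}\le K\epsilon$. Hence (5.11) is at least
$$\frac1K\Big(1-\sqrt{\rho^2+K(\omega^2+\epsilon)}\Big)_+^2+(K_2-K)\omega^2-K\epsilon-o(1).$$
Since $\rho<1$, the first term is bounded below by a positive constant when $\omega$ and $\epsilon$ are small. The second term covers the remaining values of $\omega$ once $K_2$ is large. Choosing $\epsilon$ small proves (5.10).

Now let $\Delta=x-\hat\theta$ and $M=I-\kappa A^TA$. By the mean value theorem, $\Psi(x)-\Psi(\hat\theta)=CM\Delta$, where $C$ is diagonal and $\|C-C_0\|_F\le K(\|\Delta\|+\ell^7)$. So $C$ is admissible if $\|\Delta\|^2\le\epsilon_0n$ with $\epsilon_0$ small. Put
$$\Delta'=CM\Delta,\qquad e=\Delta-\Delta'=(x-\Psi(x))-(\hat\theta-\Psi(\hat\theta)).$$
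Since $C\tilde C^{-1}C\preceq C$, we have $\Delta'^T\tilde C^{-1}\Delta'\le\langle M\Delta,\Delta'\rangle$. Applying (5.10) to $\Delta'$ gives
$$c_1\|\Delta'\|^2\le\langle Me,\Delta'\rangle+K_2\langle q,\Delta'\rangle^2/m .$$
As $\|M\|\le K$ and $\|q\|\le2B\sqrt n$, it follows that $\|\Delta\|^2\le K(\|e\|^2+\langle q,\Delta\rangle^2/n)$. Lemma 4.1 gives $\|e\|\le\|x-\Psi(x)\|+K\ell^7$, which finishes the proof. ∎

### 5.4 Proof of Lemma 4.3

By symmetry we may take $j=k+1$. Let $a$ be column $j$ of $A_k$. Let $A^\circ$ consist of the later columns, and $\theta^\circ$ of the corresponding coordinates. Let $y^\circ$ be $y_k$ minus the contribution of the first $j$ coordinates. The pair $(A^\circ,y^\circ)$ is independent of $a$.

Write $[\,\cdot\,]$ for the average over independent draws of $\theta^\circ$ from its posterior given $(A^\circ,y^\circ)$. These draws are the replicas in the lemma. For a draw $\theta'$, let
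$$e=y^\circ-A^\circ\theta',\qquad\bar\varphi=\langle a,[e]\rangle,\qquad\varphi=\langle a,e-[e]\rangle .$$

For a candidate value $u$ of $\theta_j$, put $s=(u-\theta_j)/\sigma^2$. The full residual is then $e-\sigma^2sa$. So the conditional law of $\theta_j$ given $\mathcal F_{k,k}$ is proportional to
$$\big[e^{s\langle a,e\rangle-\sigma^2s^2\|a\|^2/2}\big]\,G(du)=e^{s\bar\varphi-\sigma^2s^2/(2\kappa)}\,Y(s)\,G(du), \tag{5.12}$$
where
$$Y(s):=Y_0(s)\,e^{-\sigma^2s^2(\|a\|^2-1)/2},\qquad Y_0(s):=\big[e^{s\varphi-Q_*s^2/2}\big].$$
Here we used $\sigma^2-Q_*=\sigma^2/\kappa$. Completing the square shows that (5.12) is proportional to $Y(s)\,\nu_{r^\circ}(du)$, with $r^\circ:=\theta_j+\kappa\bar\varphi$.

The inner product of $a$ with the full residual is the $s$-derivative of the exponent on the left of (5.12). We compute its posterior mean by differentiating the right side. Since $\kappa(\bar\varphi-\sigma^2s/\kappa)=r^\circ-u$, this gives
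$$\bar r_j=r^\circ+\kappa\,\frac{\int Y'(s)\,\nu_{r^\circ}(du)}{\int Y(s)\,\nu_{r^\circ}(du)} .$$

We always have $|s|\le s_1:=2B/\sigma^2$, and $\mathrm{TV}(\nu_x,\nu_{x'})\le K|x-x'|$. The distance in the lemma is therefore at most $K\min\{1,\sup_{|s|\le s_1}(|Y-1|+|Y'|)\}$. The function $Y_0$ is entire. By Cauchy's formula, the square of this bound is at most
$$K(\|a\|^2-1)^2+K\oint_{|s|=s_1+1}|Y_0(s)-1|^2\,|ds| .$$
The first term has mean $O(1/n)$.

For the second term, fix $(A^\circ,y^\circ)$ with $\|A^\circ\|\le K$; the complementary event has exponentially small probability. The $Q_{ab}$ are then bounded. For two fixed replicas, the variables $\varphi$ are centered Gaussian in $a$, with covariances $Q_{ab}$. Put $\alpha=s^2(Q_{11}-Q_*)/2$ and $\beta=\bar s^2(Q_{22}-Q_*)/2$, where $\bar s$ is the complex conjugate. Then
$$\mathbb E_a|Y_0(s)-1|^2=\big[e^{\alpha+\beta+|s|^2Q_{12}}-e^\alpha-e^\beta+1\big].$$
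In the Taylor expansion of the right side, the only term of order less than two is $|s|^2[Q_{12}]$. It vanishes because the replicas are centered and independent. The remainder is at most $K[(Q_{11}-Q_*)^2+Q_{12}^2]$, and taking expectations proves the lemma. ∎

### 5.5 Proof of Lemma 4.4

Suppose that the bound fails along a sequence of $n$. Pass to a subsequence along which the parameters converge in $\mathcal K$, and let $\delta,\sigma,\mu,\tau_*,\mathcal I$ refer to the limit. Discard the revealed coordinates, so that we have a linear model with $m+k$ rows and $n-i$ unknowns. Define
$$d_*:=\inf\Big\{d:\ \limsup_n\frac1n\log\mathbb P\big(\|\theta^{(1)}-\theta^{(2)}\|^2\le dm\big)=0\Big\}.$$
Our supposition implies $0\le d_*<2\mu$. We will use a few more measurements to build an estimator with risk about $md_*/2$, and show that this contradicts Fact 2.

*Step 1: Blowing up.* Fix $\gamma>0$. Along a further subsequence, $\mathbb P(\|\theta^{(1)}-\theta\|^2\le(d_*+\gamma)m)\ge e^{-o(n)}$. So there is a set $\Omega$ of triples $(A,w,\theta)$, of probability $e^{-o(n)}$, on which the posterior gives mass $e^{-o(n)}$ to the ball of squared radius $(d_*+\gamma)m$ around $\theta$.

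Measure the distance between triples by
$$\big(m\|A-\tilde A\|_F^2+\|w-\tilde w\|^2\big)^{1/2}+n^{-1/2}\#\{j:\theta_j\ne\tilde\theta_j\}.$$
By Gaussian concentration and the bounded differences inequality, the distance to $\Omega$ is sub-Gaussian about its mean, with variance factor $O(1)$. It is zero with probability $e^{-o(n)}$, so it is $o(\sqrt n)$ with probability tending to one.

Thus a typical triple has a neighbor in $\Omega$ with $\|A-\tilde A\|=o(1)$ and $\|w-\tilde w\|+\|\theta-\tilde\theta\|=o(\sqrt n)$. The log-likelihoods $-\|w+A(\theta-x)\|^2/2\sigma^2$ of the two triples differ by $o(n)$, uniformly over $x$ with entries in $[-B,B]$. Consequently there is a sequence $\epsilon_n\to0$ with the following property. With probability tending to one, the posterior gives mass at least $e^{-\epsilon_nn}$ to the ball of squared radius $(d_*+2\gamma)m$ around $\theta$.

*Step 2: List decoding.* Draw $\lceil ne^{\epsilon_nn}\rceil$ replicas, and fix an integer $N>d_*/\gamma$. With probability tending to one, some $N$ of them, say $x_1,\dots,x_N$, lie in that ball. By the definition of $d_*$ and a union bound, with probability tending to one all pairs of replicas are at squared distance more than $(d_*-\gamma)m$. On these events,
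$$\Big\|\frac1N\sum_ax_a-\theta\Big\|^2=\frac1N\sum_a\|x_a-\theta\|^2-\frac1{2N^2}\sum_{a,b}\|x_a-x_b\|^2\le\Big(\frac{d_*}2+3\gamma\Big)m .$$

Form the list of all averages of $N$ replicas. It has $e^{o(n)}$ members. Fix $\alpha>0$, take $\lfloor\alpha m\rfloor$ fresh measurements, and select the member with the smallest residual on them. The squared residual of a member $x$ is distributed as $(\sigma^2+\|x-\theta\|^2/m)\chi^2_{\lfloor\alpha m\rfloor}$. By a union bound, with probability tending to one all these chi-squared variables are within a factor $1+o(1)$ of their mean.

Let $R_n$ be the minimum mean squared error from the $m+k+\lfloor\alpha m\rfloor$ measurements. Since the loss is at most $4B^2n$, we have shown that
$$\limsup_nR_n/m\le d_*/2+3\gamma. \tag{5.13}$$

*Step 3: The converse.* After rescaling, Fact 2 says that the normalized mutual information with $(1+\alpha+o(1))m$ rows tends to $\min_s\mathcal I_\alpha(s)$, where
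$$\mathcal I_\alpha(s)=I(\Theta;\Theta+\sqrt sZ)+\frac\delta2\Big((1+\alpha)\log\frac{(1+\alpha)s}{\sigma^2}+\frac{\sigma^2}s-1-\alpha\Big).$$
Let $s_\alpha$ be a minimizer. Since $\tau_*^2$ is the unique minimizer of $\mathcal I_0=\mathcal I$, we have $s_\alpha\to\tau_*^2$ as $\alpha\to0$. Also $\partial_\alpha\mathcal I_\alpha(s)\ge\frac\delta2\log(s/\sigma^2)$, so
$$\min\mathcal I_{2\alpha}-\min\mathcal I_\alpha\ge\mathcal I_{2\alpha}(s_{2\alpha})-\mathcal I_\alpha(s_{2\alpha})\ge\frac{\alpha\delta}2\log\frac{s_{2\alpha}}{\sigma^2}.$$

On the other hand, each measurement after the first $m+k+\lfloor\alpha m\rfloor$ can be predicted with mean squared error at most $\sigma^2+R_n/m$. It therefore adds at most $\frac12\log(1+R_n/(m\sigma^2))$ to the mutual information. Comparing the two bounds gives $\liminf R_n/m\ge s_{2\alpha}-\sigma^2$.

With (5.13), this gives $s_{2\alpha}-\sigma^2\le d_*/2+3\gamma$. Letting $\alpha,\gamma\to0$ yields $2\mu\le d_*$, a contradiction. ∎

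### 5.6 Proof of Theorem 3

Let $\mathsf{Af}(P,P')=\int\sqrt{dP\,dP'}$ denote the Hellinger affinity. Under the priors $G$ and $G_n$, let $f_0,f_1$ be the densities of $(A,y)$, let $\pi_0,\pi_1$ be the posteriors, and let $\bar\theta_0,\bar\theta_1$ be their means.

The joint laws of $(\theta,A,y)$ have the same affinity as the product priors. The tilted family has Fisher information $\operatorname{Var}\Theta$ at $G$, so
$$\int\sqrt{f_0f_1}\;\mathsf{Af}(\pi_0,\pi_1)=\mathsf{Af}(G,G_n)^n\to e^{-\operatorname{Var}(\Theta)/8}.$$

Fix $\sigma_1>0$ such that $\sigma_1\|A\|\le\sigma$ with probability tending to one. On this event, $y$ can be generated from $A$ and an observation $\mathcal N(\theta,\sigma_1^2I)$: multiply by $A$ and add $\mathcal N(0,\sigma^2I-\sigma_1^2AA^T)$ noise. One coordinate of that observation has Fisher information
$$J_1=\operatorname{Var}\eta_{G,\sigma_1}(\Theta+\sigma_1Z)<\operatorname{Var}\Theta .$$
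By data processing, $\liminf\int\sqrt{f_0f_1}\ge e^{-J_1/8}$. Hence there is a $c>0$ such that $\int\sqrt{f_0f_1}\,(1-\mathsf{Af}(\pi_0,\pi_1))\ge c$ for large $n$.

Now $d\pi_1/d\pi_0\propto\exp(\sum_j\theta_j/\sqrt n)$. Therefore
$$1-\mathsf{Af}(\pi_0,\pi_1)\le\mathrm{KL}(\pi_0\|\pi_1)+\mathrm{KL}(\pi_1\|\pi_0)=\frac{\langle\mathbf 1,\bar\theta_1-\bar\theta_0\rangle}{\sqrt n}\le\|\hat\theta-\bar\theta_0\|+\|\hat\theta-\bar\theta_1\|$$
for any estimator $\hat\theta$. Integrating against $\sqrt{f_0f_1}$ and applying the Cauchy–Schwarz inequality gives $c\le\mathrm{Reg}_G(\hat\theta)^{1/2}+\mathrm{Reg}_{G_n}(\hat\theta)^{1/2}$. ∎

## Appendix A: Proof of Lemma 5.2

We begin with part (d). By Markov's inequality with a large fixed moment, all entries of $n^{-1}\sum_jN_j^{\otimes4}$ are within $n^{-1/4}$ of their means, except with probability $n^{-40}$. The dimension is $O(\ell^2)$, so this gives the fourth-moment bound, and hence $\|H\|\le K$. The other assertions follow from Gaussian and chi-squared tail bounds, with a union bound over $n$ rows or $O(\ell^4)$ entries. In particular, $|x_j(c)|\le K\ell$ for all $j$ and all $c$ under consideration.

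Next we construct a net. For $|x|\le K\ell$ and $\tau\in J$, consider $k(u)=\exp(xu/\tau^2-u^2/2\tau^2)$. It is at least $e^{-K\ell}$ on $[-B,B]$, and at most $e^{K\ell}$ in modulus on the complex disc $|u|\le eB$. So the coefficient of $(u/B)^i$ in its Taylor series is at most $e^{K\ell-i}$ in modulus.

Suppose that the first $T+3$ moments of $u/B$ under two priors agree to within $e^{-T}$. Their integrals of $u^ak(u)$, for $0\le a\le3$, then differ by at most $e^{K\ell-T}$. The corresponding functions $\log p_{F,\tau}$, $\eta_{F,\tau}$, $\eta'_{F,\tau}$ and $\eta''_{F,\tau}$ therefore differ by at most $n^{-100}$ on $|x|\le K\ell$. There are $\exp(O(\ell^4))$ such moment classes.

Also discretize $c$, $\tilde c$ and the scale parameters with mesh $n^{-100}$. This takes $\exp(O(\ell^3))$ points. Passing to the net changes each quantity in (a)–(c) by $o(1)$. For the expectations and for $\mathfrak h$, we use here that the region $|x|>K\ell$ has probability at most $e^{-\ell^2/K}$ under all the mixtures involved.

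It remains to treat one point of the net. Let $\chi$ be a sufficiently large constant times $\ell^4$. Each of the following bounds fails with probability at most $2e^{-\chi}$.

For (a), each entry is a sum of i.i.d. sub-exponential variables. Bernstein's inequality bounds its deviation by $K\sqrt{n\chi}$. There are at most $(T+2)^2$ entries, so the Frobenius norm of the deviation is at most $K\ell^4\sqrt n$.

For (b), the squared norm is a sum $S$ of independent variables in $[0,4B^2]$. Bernstein's inequality gives $\sqrt S\le\sqrt{\mathbb ES}+K\sqrt\chi$.

For (c), the $x_j(c)$ are i.i.d. with density $p_{G,\tau}$. Hence $\prod_j(p_{F,\tau}/p_{G,\tau})^{1/2}(x_j(c))$ has mean $(1-\mathfrak h^2/2)^n$. Markov's inequality bounds the log-likelihood ratio by $-n\mathfrak h^2+2\chi$.

A union bound over the net and the entries completes the proof, since $\Lambda=\ell^5$. ∎
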